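\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Tbb}{\mathbb{T}}
\newcommand{\gb}{\bar g}
\newcommand{\vb}{\bar v}
\newcommand{\nb}{\bar n}
\newcommand{\tb}{\bar t}
\newcommand{\rhob}{\bar\rho}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\del}{\partial}
\newcommand{\ep}{\epsilon}
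\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Decelerating Friedmann universes]{The Stability and Instability of Decelerating Friedmann Universes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially flat FLRW solutions of the Einstein--Euler equations with equation of state $p=K\rho$ and zero cosmological constant. Their expansion is decelerated. On $\Rbb^3$ we prove, without symmetry assumptions, that they are future asymptotically stable under small localised perturbations if $0<K<1/9$, and under small localised irrotational perturbations if $0<K<1/3$. The proof combines the weak damping caused by the expansion with the dispersion of sound and gravitational waves. We also show that both ranges are optimal. For $K\geq1/9$ the expansion-normalised vorticity cannot decay, and for $1/3\leq K<1$ there are arbitrarily small, compactly supported, irrotational perturbations with future incomplete developments. On $\Tbb^3$, where there is no dispersion, we prove that arbitrarily small perturbations form shocks for every $0<K<1$.
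\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Einstein--Euler system}
A self-gravitating perfect fluid with energy density $\rhob>0$, unit four-velocity $\vb$ and pressure $K\rhob$ is governed by
\begin{equation}\label{EE}
\Ric[\gb]_{\mu\nu}-\tfrac12\Scal[\gb]\,\gb_{\mu\nu}=\bar T_{\mu\nu},\qquad
\bar\nabla_\mu\bar T^{\mu\nu}=0,\qquad
\bar T_{\mu\nu}=(1+K)\rhob\,\vb_\mu\vb_\nu+K\rhob\,\gb_{\mu\nu}.
\end{equation}
We assume $0<K<1$ and set
\[
c:=\sqrt K,\qquad \beta:=\frac{2}{1+3K},\qquad \sigma:=\beta-1=\frac{1-3K}{1+3K}.
\]
Let $\Sigma=\Rbb^3$ or $\Sigma=\Tbb^3=\Rbb^3/\mathbb Z^3$. In conformal time $t$, the spatially flat FLRW solution of \eqref{EE} on $(0,\infty)\times\Sigma$ is
\begin{equation}\label{FLRW}
\gb_F=t^{2\beta}\big(-dt^2+\delta_{ij}dx^idx^j\big),\qquad \rhob_F=3\beta^2t^{-2\beta-2},\qquad \vb_F=t^{-\beta}\del_t .
\end{equation}
In proper time $\tb$ its scale factor is proportional to $\tb^{\,\alpha}$, where $\alpha=\frac{2}{3(1+K)}<\frac23$. These are the basic decelerating models of cosmology, and $K=1/3$ describes the radiation era. This paper concerns their nonlinear stability as $t\to\infty$.

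\subsection{Previous work}
Small perturbations of a constant fluid state in Minkowski space can form shocks \cite{Ch}. Fast expansion prevents this. With a positive cosmological constant and $0<K<1/3$, the FLRW solutions are future stable \cite{RoSp,Sp12,Ol}. Fajman, Ofner, Oliynyk and Wyatt \cite{FOOW1} proved stability of the linearly expanding Milne model under \eqref{EE} for the same range of $K$. They inferred that structure formation needs decelerated expansion, which leaves the question of what happens in that regime.

\subsubsection{Compact slices}
On a \emph{fixed} background with slices $\Tbb^3$ and scale factor $\tb^{\,\alpha}$, homogeneous fluids with $0<K<1/3$ are stable if $\alpha>\frac{2}{3(1-K)}$ \cite{FOOW2}. Ofner and Oliynyk \cite{OO} proved that shocks form otherwise. For the coupled equations, Bernhardt \cite{Be} proved stability of decelerating solutions driven by a scalar field. Bernhardt, Fajman and Wyatt \cite{BFW} proved stability of the Einstein--de Sitter model, $\alpha=2/3$, for polytropic fluids of index greater than $3$. For \eqref{FLRW} itself, Marshall \cite{Ma} found numerically that small Gowdy symmetric perturbations on $\Tbb^3$ form shocks. Rendall and St\aa hl \cite{RS} had earlier proved breakdown for a class of plane symmetric data.

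\subsubsection{Non-compact slices}
The linear mode analysis of \eqref{FLRW} goes back to Lifshitz \cite{Li}. Taylor \cite{Ta} proved that the decelerating FLRW solutions of the Einstein--massless Vlasov system on $\Rbb^3$ are stable in spherical symmetry. Scalar waves on fixed FLRW backgrounds are studied in, e.g., \cite{NR,COR}. Speck \cite{Sp13} proved shock formation for a radiation fluid on fixed non-accelerating backgrounds, and Pen and Turok \cite{PT} argued that shocks form in the radiation era.

\medskip
\textit{Notation:} Greek indices run from $0$ to $3$, Latin indices from $1$ to $3$, and $x^0=t$. Repeated indices are summed. We write $\del_x$ for the spatial gradient, $\jb{x}=(1+|x|^2)^{1/2}$, $\|\cdot\|_r$ for the $L^r(\Rbb^3)$ norm, and $\hat f$ for the spatial Fourier transform. We often use
\[
3\beta K=2-\beta,\qquad 3\beta(1+K)=2(\beta+1),\qquad 3\beta(1-K)=2(2\beta-1),\qquad \beta(1-3K)=2\sigma .
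\]

\subsection{Results and technical advances}
Our main result is the following. Its precise form is Theorem \ref{thm:stab}.

\begin{thm}\label{thm:intro1}
Let $\Sigma=\Rbb^3$. The solution \eqref{FLRW} of the Einstein--Euler equations is future asymptotically stable under all small localised perturbations if $0<K<1/9$, and under all small localised irrotational perturbations if $0<K<1/3$. The perturbed spacetimes are future causally geodesically complete.
\end{thm}

This covers the expansion rates $1/2<\alpha<2/3$. To our knowledge, no cosmological solution of the Einstein equations expanding more slowly than $\tb^{\,2/3}$ was previously known to be future stable outside of symmetry. The second result, stated precisely in Theorem \ref{thm:instab}, shows that the bound $K<1/3$ and the non-compactness are both necessary.

\begin{thm}\label{thm:intro2}
Let $\Sigma=\Rbb^3$ and $1/3\leq K<1$, or let $\Sigma=\Tbb^3$ and $0<K<1$. Then \eqref{FLRW} has compactly supported irrotational perturbations, arbitrarily small in $C^\infty$, whose maximal developments are future null geodesically incomplete. On $\Tbb^3$ the gradient of the density blows up in finite time while the density stays bounded.
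\end{thm}

The thresholds have a simple origin. The expansion damps a sound wave by the factor $t^{-\sigma}$, which is never integrable. On $\Rbb^3$ dispersion contributes another factor $t^{-1}$, and $t^{-1-\sigma}$ is integrable exactly when $K<1/3$. The rotational part of the velocity does not disperse. It decays like $t^{-2\sigma}$, which is integrable exactly when $K<1/9$.

\subsubsection{A scale invariant Fuchsian system}
In Section \ref{sec:form} we write \eqref{EE} as a symmetrisable hyperbolic system
\[
\del_tW+A^j(W)\del_jW=t^{-1}B(W)
\]
that is invariant under $(t,x)\mapsto(\lambda t,\lambda x)$. We use a conformal wave gauge modelled on that of Oliynyk \cite{Ol}; see also \cite{Ri,Be,BFW}. The matrix $B'(0)$ couples the fluid and the metric at the critical rate $t^{-1}$. It has no sign, so the Fuchsian existence theory used in \cite{FOOW1} does not apply.

\subsubsection{Uniform estimates across the horizon scale}
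The central linear estimate, Proposition \ref{prop:lin}, bounds the evolution of the frequency $\xi$ from time $s$ to time $t$ by $(\jb{s\xi}/\jb{t\xi})^{\sigma}$. For $t|\xi|\gg1$ a normal form removes the coupling, because light, sound and vorticity travel at different speeds. For $t|\xi|\lesssim1$ the reduced equations have growing modes. We exclude them by using the gauge condition as an evolution equation for the lapse and shift, as was done for spatial averages in \cite{Be,BFW}.

\subsubsection{Dispersion and the nonlinear problem}
The scaling and rotation vector fields turn this bound into pointwise decay, in the spirit of \cite{KS,GMS}. At top order we only prove that the energy grows at most polynomially. The exponent does not depend on the number of derivatives, so interpolation closes the argument in Sections \ref{sec:nonlin} and \ref{sec:proof}. In Section \ref{sec:instab} we prove Theorem \ref{thm:intro2} by the method of Lax and John \cite{Lax,Jo}, applied to Riemann invariants of the coupled system.

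\subsection{Conclusions}
For $0<K<1$, the flat FLRW solution on $\Rbb^3$ is stable under localised irrotational perturbations if and only if $K<1/3$. Thus deceleration alone does not lead to structure formation, and the radiation universe is the borderline unstable case. On $\Tbb^3$ the instability observed in \cite{Ma} holds in the whole range.

Our fall-off conditions exclude a $1/|x|$ tail in the metric, that is, a net excess of mass. For rotational data with $1/9\leq K<1/3$ we show that the decay estimate of Theorem \ref{thm:stab} fails (Remark \ref{rem:vort}), but we do not decide whether singularities form.

\section{The Fuchsian formulation}\label{sec:form}

\subsection{The conformal equations}

\begin{Def}[Conformal variables]
Let $\eta$ be the Minkowski metric. We set
\[
g:=t^{-2\beta}\gb,\qquad h:=g-\eta,\qquad v^\mu:=t^\beta\vb^\mu,\qquad \rhob=:\rhob_F\,e^{(1+K)\zeta},\qquad w_i:=e^{K\zeta}v_i,
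\]
and
\[
p_{\mu\nu}:=t\del_th_{\mu\nu},\qquad q_{j\mu\nu}:=t\del_jh_{\mu\nu},\qquad W:=(h,p,q,\zeta,w).
\]
Indices are moved with $g$, whose connection and Christoffel symbols are $\nabla$ and $\Gamma^\lambda_{\mu\nu}$. The solution \eqref{FLRW} corresponds to $W=0$.
\end{Def}

Put $\nb:=\rhob^{1/(1+K)}$. The Euler equations state that $\nb\vb$ is divergence free and that $\vb$ lies in the kernel of $d(\nb^K\gb(\vb,\cdot))$. Since $\nb$ is a constant multiple of $t^{-3\beta}e^\zeta$, they are equivalent to
\begin{equation}\label{Euler}
\nabla_\mu(e^\zeta v^\mu)=0,\qquad v^\mu\omega_{\mu\nu}=0,\qquad\text{where}\quad \omega:=d\big(t^{2\sigma}e^{K\zeta}v_\mu dx^\mu\big).
\end{equation}
The fluid is \emph{irrotational} if $\omega=0$.

\begin{Def}[Wave gauge]
We impose $H^\mu=0$, where
\[
H^\mu:=g^{\kappa\lambda}\Gamma^\mu_{\kappa\lambda}-\frac{2\beta}{t}\big(g^{\mu0}+\delta^\mu_0\big).
\]
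\end{Def}

\begin{lem}[The reduced Einstein equations]\label{lem:red}
We have $\Ric[\gb]_{\mu\nu}=\mathcal R_{\mu\nu}+\nabla_{(\mu}H_{\nu)}+\frac\beta tH^0g_{\mu\nu}$, where
\[
\mathcal R_{\mu\nu}=-\tfrac12g^{\kappa\lambda}\del_\kappa\del_\lambda g_{\mu\nu}+Q_{\mu\nu}+\frac\beta t\del_tg_{\mu\nu}
+\frac{\beta}{t^2}\Big(2\beta\delta^0_\mu\delta^0_\nu-2\delta^0_{(\mu}g_{\nu)0}+(g^{00}+2\beta)g_{\mu\nu}\Big)
\]
and $Q$ is a quadratic form in $\del g$ with coefficients smooth in $g$. If $H=0$, the Einstein equations become
\begin{equation}\label{red}
\mathcal R_{\mu\nu}=\frac{\beta}{t^2}\,e^{(1+K)\zeta}\big(2(\beta+1)v_\mu v_\nu+(2\beta-1)g_{\mu\nu}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $\Phi=\beta\log t$ and regard $\Gamma^\mu=g^{\kappa\lambda}\Gamma^\mu_{\kappa\lambda}$ as a vector field. We use the standard identities
\begin{align*}
\Ric[\gb]&=\Ric[g]-2\nabla^2\Phi+2\,d\Phi\otimes d\Phi-\big(\Box_g\Phi+2|d\Phi|_g^2\big)g,\\
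\Ric[g]_{\mu\nu}&=-\tfrac12g^{\kappa\lambda}\del_\kappa\del_\lambda g_{\mu\nu}+\nabla_{(\mu}\Gamma_{\nu)}+Q_{\mu\nu}.
\end{align*}
Insert $\Gamma=H+2\nabla\Phi+\frac{2\beta}t\del_t$. The Hessians of $\Phi$ cancel, and the last summand contributes $\frac\beta t\del_tg_{\mu\nu}-\frac{2\beta}{t^2}\delta^0_{(\mu}g_{\nu)0}$. Moreover $\Box_g\Phi+2|d\Phi|^2_g=-\frac{\beta}{t^2}(g^{00}+2\beta)-\frac\beta tH^0$. This gives the formula for $\Ric[\gb]$. The right side of \eqref{red} is the trace reversal of $\bar T$.
\end{proof}

\subsection{The first order system and its linearisation}

\begin{lem}[Fuchsian form]\label{lem:Fuchs}
For small $W$, equations \eqref{Euler} and \eqref{red} are equivalent to a system
\begin{equation}\label{sys}
\del_tW+A^j(W)\del_jW=t^{-1}B(W)
\end{equation}
together with the constraint $q_j=t\del_jh$, which \eqref{sys} propagates. Furthermore $tH=\Hc(W)$. Here $A^j,B,\Hc$ are smooth, $B(0)=0$, $\Hc(0)=0$, and there is a smooth, symmetric, positive definite $A^0(W)$ such that each $A^0A^j$ is symmetric. The system and the conditions $q_j=t\del_jh$, $\Hc(W)=0$ are invariant under $W(t,x)\mapsto W(\lambda t,\lambda x)$ and under the tensorial action of spatial rotations.
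\end{lem}

\begin{proof}
Multiplying \eqref{red} by $2t$ gives
\[
-g^{00}\del_tp-2g^{0j}\del_jp-g^{ij}\del_iq_j=t^{-1}\cdot(\text{smooth function of }W).
\]
Together with $g^{ij}(\del_tq_j-\del_jp)=t^{-1}g^{ij}q_j$ and $\del_th=t^{-1}p$, this is symmetric hyperbolic. The last two equations imply $\del_t(t^{-1}q_j-\del_jh)=0$.

Equations \eqref{Euler} read
\[
v^\mu\del_\mu\zeta+\nabla_\mu v^\mu=0,\qquad
v^\mu\nabla_\mu v_\nu+(\delta^\mu_\nu+v^\mu v_\nu)\big(K\del_\mu\zeta+2\sigma t^{-1}\delta^0_\mu\big)=0 .
\]
Regard the unit vector $v$ as a function of $g$ and $(v_i)$. The vectors $e^i:=\del v/\del v_i$ form a basis of $v^\perp$. Multiply the first equation by $K$ and contract the second with $e^i$. The terms containing derivatives of $(\zeta,v_i)$ are then
\[
Kv^\mu\del_\mu\zeta+K(e^j)^\mu\del_\mu v_j,\qquad K(e^i)^\mu\del_\mu\zeta+g(e^i,e^j)v^\mu\del_\mu v_j ,
\]
which is symmetric hyperbolic near $W=0$. All other terms are $t^{-1}$ times smooth functions of $W$, because $\del g=t^{-1}(p,q)$. The change of variables $(\zeta,v_i)\mapsto(\zeta,w_i)$ preserves symmetrisability. The remaining claims are immediate from the construction.
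\end{proof}

\begin{lem}[The linearised system]
Let $\Lc:=\del_t+A^j(0)\del_j-t^{-1}B'(0)$. For $V=(h,p,q,\zeta,w)$, the equation $\Lc V=0$ is
\begin{equation}\label{lin}
\begin{aligned}
t\del_th&=p,& t\del_t\zeta+t\del_kw_k&=q_{k0k}-\tfrac12p_{kk},\\
t\del_tq_j-t\del_jp&=q_j,& t\del_tw_i+Kt\del_i\zeta&=-2\sigma w_i+\tfrac12q_{i00},\\
t\del_tp-t\del_jq_j&=-(2\beta-1)p+\ell,\qquad
\end{aligned}
\end{equation}
where
\begin{gather*}
\ell_{00}=4(\beta+1)\zeta-2\beta(2\beta+1)h_{00},\qquad \ell_{0i}=2\beta h_{0i}-4\beta(\beta+1)w_i,\\
\ell_{ij}=2\beta\big(h_{00}+(2\beta-1)(1+K)\zeta\big)\delta_{ij}.
\end{gather*}
The components of $G=\Hc'(0)V$ are
\begin{equation}\label{lingauge}
G^0=\tfrac12(p_{00}+p_{kk})+2\beta h_{00}-q_{k0k},\qquad
G^i=-p_{0i}-2\beta h_{0i}+q_{kik}-\tfrac12(q_{ikk}-q_{i00}).
\end{equation}
\end{lem}

\begin{proof}
To first order in $W$,
\begin{gather*}
g^{00}=-1-h_{00},\qquad g^{0i}=h_{0i},\qquad \sqrt{-\det g}=1+\tfrac12(h_{kk}-h_{00}),\\
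v^0=1+\tfrac12h_{00},\qquad v_0=-1+\tfrac12h_{00},\qquad v^i=w_i-h_{0i},
\end{gather*}
and $\Gamma_\mu=\eta^{\kappa\lambda}(\del_\kappa h_{\lambda\mu}-\frac12\del_\mu h_{\kappa\lambda})$. Substitute these into \eqref{Euler}, \eqref{red} and the definition of $H$.
\end{proof}

\section{Estimates for the linearised system}\label{sec:lin}

Until the end of Section \ref{sec:proof} we assume $0<K<1/3$, so that $0<\sigma<1$.

\subsection{Estimates at fixed frequency}

\begin{Def}[Characteristic variables]\label{def:y}
We call $V=(h,p,q,\zeta,w)\in C([1,T),H^1)\cap C^1([1,T),L^2)$ \emph{admissible} if $p=t\del_th$ and $q_j=t\del_jh$. For $\xi\neq0$ put $n=\xi/|\xi|$ and $\tau=t|\xi|$. We define $y=(y_a)$, indexed by the five distinct speeds $a\in\{0,\pm c,\pm1\}$, by
\[
y_{\pm1}:=\hat p\pm n_j\hat q_j,\qquad y_{\pm c}:=n\cdot\hat w\mp c\hat\zeta,\qquad y_0:=\hat w-(n\cdot\hat w)n .
\]
\end{Def}

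For admissible $V$ we have $\hat q_j=i\tau n_j\hat h$. Hence $y$ determines $\hat V$, and
\begin{equation}\label{hq}
\hat q_j=\tfrac12n_j(y_1-y_{-1}),\qquad \hat h=(y_1-y_{-1})/(2i\tau).
\end{equation}

\begin{prop}\label{prop:lin}
Let $V$ be admissible, $F:=\Lc V$ and $G:=\Hc'(0)V$. Then for almost every $\xi$,
\begin{equation}\label{linest}
\jb{t\xi}^\sigma|\hat V(t,\xi)|\lesssim\jb{\xi}^\sigma|\hat V(1,\xi)|+\int_1^t\jb{s\xi}^\sigma\big(|\hat F(s,\xi)|+s^{-1}|\hat G(s,\xi)|\big)\,ds,
\end{equation}
with a constant depending only on $K$.
\end{prop}

\begin{proof}
Fix $\xi$, and let $\tau_0\geq1$ be a large constant depending on $K$. It suffices to prove \eqref{linest}, with an arbitrary initial time, separately in the ranges $\tau\geq\tau_0$ and $\tau\leq\tau_0$.

\emph{The range $\tau\geq\tau_0$.} We have $-(2\beta-1)\hat p\pm n_j\hat q_j=-\sigma y_{\pm1}-\beta y_{\mp1}$ and $-2\sigma\, n\cdot\hat w=-\sigma y_c-\sigma y_{-c}$. So \eqref{lin} gives, for all $\tau>0$,
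\begin{equation}\label{yeq}
t\del_ty_a=(ia\tau-\sigma_a)y_a+\sum_{b\neq a}B_{ab}\,y_b+O\big(|\hat h|+t|\hat F|\big).
\end{equation}
Here $\sigma_0=2\sigma$, $\sigma_a=\sigma$ for $a\neq0$, and the linear maps $B_{ab}$ are bounded and depend only on $n$. By \eqref{hq}, $|\hat h|\lesssim|y|/\tau$, so $|\hat V|\simeq|y|$ in the present range. Set
\[
\tilde y_a:=y_a+\sum_{b\neq a}\frac{B_{ab}\,y_b}{i(a-b)\tau}.
\]
For $\tau_0$ large we have $|\tilde y|\simeq|y|$. Since $1+\frac{b}{a-b}=\frac{a}{a-b}$, equation \eqref{yeq} becomes
\[
t\del_t\tilde y_a=(ia\tau-\sigma_a)\tilde y_a+O\big(\tau^{-1}|\tilde y|+t|\hat F|\big).
\]
Thus $t\del_t(\tau^\sigma|\tilde y|)\leq C\tau^{-1}\tau^\sigma|\tilde y|+C\tau^\sigma t|\hat F|$. As $\int_{\tau_0}^\infty\tau^{-2}d\tau\leq1$, Gr\"onwall's inequality gives the claim.

\emph{The range $\tau\leq\tau_0$.} Let $u=(\hat h,\hat p,\hat\zeta,\hat w)$. Then $|\hat q|\lesssim\tau|u|$ and $|\hat V|\simeq|u|$. In the equations $t\del_th_{0\mu}=p_{0\mu}$, and only there, we eliminate $p_{0\mu}$ by \eqref{lingauge}. This gives
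\begin{equation}\label{low}
t\del_tu=B_0u+O\big(\tau|u|+t|\hat F|+|\hat G|\big)
\end{equation}
with a constant matrix $B_0$. Dropping hats, the system $u'=B_0u$ is
\begin{gather*}
h_{00}'=-4\beta h_{00}-p_{kk},\qquad h_{0i}'=-2\beta h_{0i},\qquad h_{ij}'=p_{ij},\\
p'=-(2\beta-1)p+\ell,\qquad \zeta'=-\tfrac12p_{kk},\qquad w'=-2\sigma w .
\end{gather*}
The variables $(h_{00},p_{kk},\zeta)$ form a closed subsystem with matrix
\[
\begin{pmatrix}-4\beta&-1&0\\ 6\beta&1-2\beta&4(2\beta-1)(\beta+1)\\ 0&-\frac12&0\end{pmatrix}.
\]
Its characteristic polynomial is $(m+4\beta-2)\big(m^2+(2\beta+1)m+4\beta(\beta+1)\big)$, and all roots have negative real part. So these variables decay exponentially, as do $h_{0i}$ and $w$. Because $\ell$ does not involve $h_{ij}$, all of $p$ then decays exponentially, and $h_{ij}$ stays bounded. Hence $\sup_{s\geq0}|e^{sB_0}|<\infty$. Since $\int\tau\,dt/t\leq\tau_0$ over the present range, the claim follows from \eqref{low} by variation of constants and Gr\"onwall's inequality.
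\end{proof}

\subsection{A dispersive estimate}
Let $S:=t\del_t+x^j\del_j$ and $|D|=\sqrt{-\Delta}$. We denote by $P_\lambda$ a smooth Littlewood--Paley projection to $|\xi|\simeq\lambda$.

\begin{lem}\label{lem:disp}
Let $a\neq0$ be real. For $\lambda t\geq1$ and any function $u(t,x)$ for which the right side is finite,
\[
\|P_\lambda u(t)\|_\infty\lesssim_a\frac{\lambda^{1/2}\log(2+\lambda t)}{t}\Big(\|u\|_2+\|Su\|_2+\|x\times\del_xu\|_2+t\,\|(\del_t-ia|D|)u\|_2\Big).
\]
\end{lem}

\begin{proof}
Denote the bracket by $\mathcal N$ and let $f=e^{-iat|D|}u(t)$. Then
\[
e^{iat|\xi|}\,\xi\cdot\del_\xi\hat f=-\widehat{Su}-3\hat u+t(\del_t-ia|\xi|)\hat u,\qquad
e^{iat|\xi|}\,\xi\times\del_\xi\hat f=\xi\times\del_\xi\hat u .
\]
Hence $\|\hat f\|_2+\||\xi|\del_\xi\hat f\|_2\lesssim\mathcal N$, and so $\|\jb{\lambda x}P_\lambda f\|_2\lesssim\mathcal N$. By the standard wave kernel bound, $P_\lambda u(t)$ is the convolution of $P_\lambda f$ with a kernel of size $O\big(\lambda^3(\lambda t)^{-1}\jb{\lambda|x|-\lambda|a|t}^{-2}\big)$. The Cauchy--Schwarz inequality and rescaling give
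\[
\|P_\lambda u(t)\|_\infty\lesssim\lambda^{1/2}t^{-1}\mathcal N\,\sup_x\Big(\int\jb{|x-x'|-\lambda|a|t}^{-4}\jb{x'}^{-2}dx'\Big)^{1/2}.
\]
A sphere of radius $r$ meets a ball of radius $2^k$ in a set of area $O(\min(r^2,4^k))$. Summing over $k\geq0$, the integral of $\jb{x'}^{-2}$ over any sphere of radius $r$ is $O(\log(2+r))$. The displayed integral is therefore $O(\log(2+\lambda t))$.
\end{proof}

\section{The Einstein--Euler equations near a flat FLRW background}\label{sec:nonlin}

Initial data $(g_0,k_0,\rho_0,u_0)$ consist of the induced metric, the second fundamental form, the density, and the pull-back of $\gb(\vb,\cdot)$. We choose the sign of $k_0$ so that \eqref{FLRW} has data $(\delta_{ij},-\beta\delta_{ij},3\beta^2,0)$ at $t=1$.

\begin{Def}[Weighted norms]
For a tensor field $f$ on $\Rbb^3$ we set
\[
\|f\|_{N,\nu}:=\|\jb x^\nu f\|_2+\|\jb x^{1+\nu}\del_xf\|_{H^{N-1}} .
\]
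\end{Def}

\begin{thm}\label{thm:stab}
Let $0<K<1/3$ and $0<\kappa<\nu\leq\sigma$. There are $N\in\mathbb N$ and $\ep_0,C>0$ with the following property. Let $(g_0,k_0,\rho_0,u_0)$ be a smooth solution of the constraint equations of \eqref{EE} on $\Rbb^3$ with
\begin{equation}\label{small}
\|g_0-\delta_{ij}\|_{N+1,\nu}+\|k_0+\beta\delta_{ij}\|_{N,\nu}+\|\rho_0-3\beta^2\|_{N,\nu}+\|u_0\|_{N,\nu}\leq\ep\leq\ep_0 .
\end{equation}
Assume that one of the following holds:
\begin{enumerate}
\item[(a)] the data are irrotational, that is, $d(\rho_0^{K/(1+K)}u_0)=0$;
\item[(b)] $K<1/9$ and $\kappa<2\sigma-1$.
\end{enumerate}
Then the maximal globally hyperbolic development is future causally geodesically complete. The future of the initial slice is covered by coordinates $(t,x)\in[1,\infty)\times\Rbb^3$ in which $H=0$ and
\begin{equation}\label{decay}
\|W(t)\|_2\leq C\ep\,t^{-\nu},\qquad \|W(t)\|_{C^1}\leq C\ep\,t^{-1-\kappa}.
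\end{equation}
\end{thm}

\begin{rem}
By \eqref{decay} and \eqref{sys}, the shear and vorticity of the fluid divided by the Hubble rate $\beta t^{-\beta-1}$ are $O(\ep t^{-\kappa})$. So is the Weyl curvature in the fluid frame divided by the square of the Hubble rate. Thus the solution also approaches \eqref{FLRW} in a gauge independent sense.
\end{rem}

\begin{rem}
Near the background, the constraints can be solved algebraically for $(\rho_0,u_0)$. Hence every small, sufficiently regular and decaying perturbation of $(g_0,k_0)$ gives data satisfying \eqref{small}. These data are irrotational if, for example, $k_0+\beta g_0$ is trace and divergence free with respect to $g_0$.
\end{rem}

\subsection{Local existence and bootstrap assumptions}
Fix $C_0>0$, depending only on $K$, such that
\begin{equation}\label{C0}
|V\cdot A^0(W)B'(0)V|\leq C_0\,V\cdot A^0(W)V
\end{equation}
for all vectors $V$ and all small $W$. Put $\kappa_*=\nu$ in case (a) and $\kappa_*=\min(\nu,2\sigma-1)$ in case (b), so that $\kappa<\kappa_*$. We choose, in this order, a number $\delta_1$, an integer $M$, a number $\delta_2$ and an integer $N$ with
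\begin{equation}\label{param}
\delta_1=\frac\kappa4,\qquad \delta_1(M-1)\geq C_0+1,\qquad \delta_2=\frac{\kappa_*-\kappa}{M+2},\qquad \delta_2(N-M-3)\geq C_0+2 .
\end{equation}
Implicit constants may depend on these parameters, but not on $\ep$ or on the time of existence.

At $t=1$ we set $g_{00}=-1$, $g_{0i}=0$, $g_{ij}=(g_0)_{ij}$, $p_{ij}=-2(k_0+\beta g_0)_{ij}$, $q_j=\del_jh$, $\rhob=\rho_0$ and $v_i=(u_0)_i$. By \eqref{lingauge}, the equation $\Hc(W)=0$ determines $p_{0\mu}$ as a smooth function of the other components. Thus $\|W(1)\|_{N,\nu}\lesssim\ep$.

The theory of symmetrisable hyperbolic systems \cite[Ch.~16]{TaPDE} gives a smooth solution $W\in C([1,T),H^N)$ of \eqref{sys}, which continues as long as $\|W\|_{C^1}$ stays small. The gauge propagates by the usual argument, cf.\ \cite{Ri}. Namely, by Lemma \ref{lem:red}, the Euler equations and the Bianchi identity, $H$ solves a linear homogeneous system of wave equations. At $t=1$ we have $H=0$, and the constraints give $\del_tH=0$. Hence $H\equiv0$, and $W$ defines a solution of \eqref{EE}.

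We make the bootstrap assumptions
\begin{equation}\label{boot}
\|W(t)\|_{C^{M+1}}\leq\ep^{1/2}t^{-1-\kappa},\qquad \|W(t)\|_{H^1}\leq\ep^{1/2}\qquad\text{for }1\leq t<T .
\end{equation}
For small $\ep$ they hold when $T$ is close to $1$.

\begin{Def}[Commuted variables]
Let $\Omega_1,\Omega_2,\Omega_3$ generate the tensorial action of rotations, so that $\Omega_iW$ is $(x\times\del_x)_iW$ plus a constant matrix times $W$. We put $\mathcal V:=\{W,SW,\Omega_1W,\Omega_2W,\Omega_3W\}$.
\end{Def}

By the invariance in Lemma \ref{lem:Fuchs}, each $V\in\mathcal V\setminus\{W\}$ satisfies the relations $p=t\del_th$, $q_j=t\del_jh$ and
\begin{equation}\label{commuted}
\del_tV+A^j(W)\del_jV+\big((A^j)'(W)V\big)\del_jW=t^{-1}B'(W)V,\qquad \Hc'(W)V=0 .
\end{equation}
Consequently, for all $V\in\mathcal V$,
\begin{equation}\label{quad}
|\Lc V|+|\Hc'(0)V|\lesssim\big(|W|+|\del_xW|\big)|V|+|W||\del_xV| .
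\end{equation}
Using \eqref{sys} to express $\del_tW(1)$, we also have
\begin{equation}\label{Vdata}
\|V(1)\|_{H^M}+\|\jb x^\nu V(1)\|_2\lesssim\ep,\qquad V\in\mathcal V .
\end{equation}
Existence in $H^M$ and local uniqueness for the linear hyperbolic system \eqref{commuted} show that $V\in C([1,T),H^M)$. In particular every $V\in\mathcal V$ is admissible.

\subsection{Energy estimates of higher order}

\begin{lem}\label{lem:high}
Under \eqref{boot}, $\|W(t)\|_{H^N}+\sum_{V\in\mathcal V}\|V(t)\|_{H^M}\lesssim\ep\,t^{C_0}$.
\end{lem}

\begin{proof}
For a spatial multi-index $I$ with $|I|\leq N$, write
\[
\big(\del_t+A^j(W)\del_j\big)\del^IW=t^{-1}B'(0)\del^IW+\mathcal F_I .
\]
The Moser estimates give $\|\mathcal F_I\|_2\lesssim\|W\|_{C^1}\|W\|_{H^N}$, and \eqref{sys} gives $\|\del_tW\|_\infty\lesssim\|W\|_{C^1}$. By \eqref{C0} and integration by parts, the energy $E_N=\sum_{|I|\leq N}\int\del^IW\cdot A^0(W)\del^IW$ satisfies
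\[
\del_tE_N\leq\big(2C_0t^{-1}+C\|W\|_{C^1}\big)E_N .
\]
Since $\|W\|_{C^1}$ is integrable by \eqref{boot}, we get $E_N\lesssim\ep^2t^{2C_0}$. For $V\neq W$ we argue in the same way from \eqref{commuted} with $|I|\leq M$. There the Leibniz rule gives $\|\mathcal F_I\|_2\lesssim\|W\|_{C^{M+1}}\|V\|_{H^M}$.
\end{proof}

\subsection{Decay estimates of lower order}

\begin{prop}\label{prop:L2}
Under \eqref{boot} and for small $\ep$, every $V\in\mathcal V$ satisfies $\|V(t)\|_2\lesssim\ep\,t^{-\nu}$ and $\|V(t)\|_{H^1}\lesssim\ep$.
\end{prop}

\begin{proof}
Let $\Ec(t)=\sup_{1\leq s\leq t}s^\nu\sum_{V\in\mathcal V}\|V(s)\|_2$. Splitting frequencies at $t^{\delta_1}$ and using Lemma \ref{lem:high} and \eqref{param}, we find
\begin{equation}\label{interp}
\|V(t)\|_{H^1}\lesssim t^{\delta_1}\|V(t)\|_2+t^{-\delta_1(M-1)}\|V(t)\|_{H^M}\lesssim t^{\delta_1-\nu}\big(\Ec(t)+\ep\big).
\end{equation}
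Since $\nu\leq\sigma$, for $s\leq t$ we have
\[
\big(\jb{s\xi}/\jb{t\xi}\big)^\sigma\leq\big(\jb{s\xi}/\jb{t\xi}\big)^\nu\leq t^{-\nu}\big(s^\nu+|\xi|^{-\nu}\big).
\]
The duals of the Hardy and Sobolev inequalities give $\||\xi|^{-\nu}\hat f\|_2\lesssim\||x|^\nu f\|_2$ and $\||\xi|^{-\nu}\hat f\|_2\lesssim\|f\|_r$, where $\frac1r=\frac12+\frac\nu3$. Put $J=|\Lc V|+|\Hc'(0)V|$. Proposition \ref{prop:lin} and \eqref{Vdata} yield
\[
t^\nu\|V(t)\|_2\lesssim\ep+\int_1^t\big(s^\nu\|J(s)\|_2+\|J(s)\|_r\big)\,ds .
\]
Interpolating between the two bounds in \eqref{boot} gives $\||W|+|\del_xW|\|_{3/\nu}\lesssim\ep^{1/2}s^{-1+2\nu/3}$. By \eqref{quad}, H\"older's inequality and \eqref{interp}, it follows that
\[
s^\nu\|J\|_2+\|J\|_r\lesssim\ep^{1/2}\big(s^{-1-\kappa+\delta_1}+s^{-1-\nu/3+\delta_1}\big)\big(\Ec(s)+\ep\big).
\]
Both powers are integrable because $\delta_1<\min(\kappa,\nu/3)$. Thus $\Ec\lesssim\ep+\ep^{1/2}\Ec$, so $\Ec\lesssim\ep$. The $H^1$ bound follows from \eqref{interp}.
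\end{proof}

\begin{lem}[Vorticity]\label{lem:vort}
Under \eqref{boot}, $\|\operatorname{curl}w(t)\|_2\lesssim\ep\,t^{-2\sigma}$. In case \textup{(a)}, $\operatorname{curl}w\equiv0$.
\end{lem}

\begin{proof}
Let $X=v/v^0=\del_t+X^k\del_k$. By \eqref{Euler} and Cartan's formula, the Lie derivative of $\omega$ along $X$ vanishes. Its spatial components $\omega_{ij}=t^{2\sigma}(\del_iw_j-\del_jw_i)$ therefore satisfy
\begin{equation}\label{transport}
X\omega_{ij}+\omega_{kj}\del_iX^k+\omega_{ik}\del_jX^k=0 .
\end{equation}
Here $\|\del_xX\|_\infty\lesssim\|W\|_{C^1}$ is integrable in time. So along each flow line $|(\omega_{ij})|$ stays comparable to its initial value, and the Jacobian of the flow stays comparable to $1$. Both claims follow.
\end{proof}

\begin{rem}\label{rem:vort}
The restriction $K<1/9$ in case (b) is necessary. Suppose that a global solution satisfies the second bound in \eqref{decay} for some $\kappa>0$, and that its data are not irrotational. The argument just given shows that $\|\operatorname{curl}w(t)\|_\infty\gtrsim t^{-2\sigma}$. Hence $2\sigma\geq1+\kappa$, which forces $K<1/9$.
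\end{rem}

\section{Proof of global existence and stability}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Assume \eqref{boot}. Let $u_a$ be the inverse Fourier transform of the variable $y_a$ associated with $V=W$ in Definition \ref{def:y}. Each $u_a$ arises from $W$ through a Fourier multiplier that is smooth away from the origin and homogeneous of degree $0$. Such a multiplier commutes with $S$, and its commutator with $x\times\del_x$ is of the same type. Moreover \eqref{yeq}, \eqref{quad} and \eqref{boot} give
\[
t\|(\del_t-ia|D|)u_a\|_2\lesssim\|W\|_2+t\|\Lc W\|_2\lesssim\|W\|_2 .
\]
For $a\neq0$ and $\lambda t\geq1$, Lemma \ref{lem:disp} and Proposition \ref{prop:L2} now yield
\[
\|P_\lambda u_a(t)\|_\infty\lesssim\ep\,\lambda^{1/2}t^{-1-\nu}\log(2+\lambda t).
\]
For $a=0$, Bernstein's inequality and Lemma \ref{lem:vort} give $\|P_\lambda u_a\|_\infty\lesssim\lambda^{1/2}\|\operatorname{curl}w\|_2\lesssim\ep\lambda^{1/2}t^{-1-\kappa_*}$. By Definition \ref{def:y} and \eqref{hq}, $P_\lambda W$ is recovered from the $P_\lambda u_a$ by convolution with kernels that are bounded in $L^1$, uniformly for $\lambda t\geq1$. Hence
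\begin{equation}\label{mid}
\|P_\lambda W(t)\|_\infty\lesssim\ep\,\lambda^{1/2}t^{-1-\kappa_*}\log(2+\lambda t),\qquad\lambda t\geq1 .
\end{equation}

We decompose $W(t)$ dyadically. For frequencies below $1/t$ we use Bernstein's inequality and Proposition \ref{prop:L2}. Between $1/t$ and $t^{\delta_2}$ we use \eqref{mid}. Above $t^{\delta_2}$ we use Bernstein's inequality and Lemma \ref{lem:high}. By \eqref{param}, this gives
\[
\|W(t)\|_{C^{M+1}}\lesssim\ep\Big(t^{-\frac32-\nu}+t^{\delta_2(M+\frac32)-1-\kappa_*}\log(2+t)+t^{C_0-\delta_2(N-M-\frac52)}\Big)\lesssim\ep\,t^{-1-\kappa}.
\]
Together with Proposition \ref{prop:L2}, this improves both assumptions in \eqref{boot} when $\ep_0$ is small. The solution is therefore global and satisfies \eqref{decay}.

It remains to prove completeness. Since $g$ is uniformly close to $\eta$, the region $t\geq1$ is a future Cauchy development of $\{t=1\}$, and $t\to\infty$ along every future inextendible causal curve. Let $x(s)$ be a future directed causal geodesic of $\gb$ with affine parameter $s$, and put $\pi_\mu=\gb_{\mu\nu}\dot x^\nu$. Then
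\[
\dot\pi_i=-\tfrac12t^{-2\beta}\,\del_ig^{\mu\nu}\pi_\mu\pi_\nu,\qquad \dot t\simeq t^{-2\beta}|\pi| .
\]
Since $t^{-2\beta}g^{\mu\nu}\pi_\mu\pi_\nu$ is constant, $|\pi|\lesssim|(\pi_i)|+t^\beta$. As $|\del g|\lesssim t^{-2}$, we obtain $|d\pi_i/dt|\lesssim t^{-2}(|(\pi_j)|+t^\beta)$, and so $|\pi|\lesssim t^\beta$. Thus $\dot t$ is bounded and $s\to\infty$. A future complete development has no proper globally hyperbolic extension to the future, so we have constructed the entire future of the initial slice.
\end{proof}

\section{Proof of instability}\label{sec:instab}

In this section $0<K<1$, so that $\beta>1/2$ and $-1/2<\sigma<1$. The argument is independent of Sections \ref{sec:lin}--\ref{sec:proof}.

\begin{thm}\label{thm:instab}
Let $\Sigma=\Rbb^3$ and $1/3\leq K<1$, or let $\Sigma=\Tbb^3$ and $0<K<1$. There is a family of smooth irrotational solutions of the constraints, indexed by small $\ep>0$, with the following properties.
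\begin{enumerate}
\item[(i)] The data equal those of \eqref{FLRW} outside a fixed compact set and converge to them in $C^\infty$ as $\ep\to0$.
\item[(ii)] Each maximal globally hyperbolic development contains a future incomplete null geodesic. It also contains a future inextendible fluid worldline of finite length along which $\log\rhob$ is bounded.
\item[(iii)] If $\Sigma=\Tbb^3$, the development contains a slab $[1,T_*)\times\Tbb^3$ with $T_*<\ep^{-1/(1-\sigma)}$ on which $\log\rhob$ is bounded, while $d\rhob$ is unbounded in the rest frame of the fluid.
\end{enumerate}
\end{thm}

\subsection{Initial data and equations of motion}
Put $\varkappa=1$ for $\Rbb^3$ and $\varkappa=0$ for $\Tbb^3$. Let $d\Sigma^2$ be the round metric on $\mathbb S^2$ or the flat metric on $\Tbb^2$, respectively. We first fix $\delta>0$ small with $1/\delta\in\mathbb N$, and then take $\ep\ll\delta$. Constants below are independent of $\delta$ and $\ep$.

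\begin{Def}[Initial data]
Fix $0\neq\chi\in C_c^\infty((-1,0))$ and define
\begin{align*}
g_0&=\Big(1-\ep\delta\,\chi\big(\tfrac{R-c}{\delta}\big)\Big)^{-1}dR^2+R^2d\Sigma^2&&\text{if }\varkappa=1,\\
g_0&=dx^2+R^2d\Sigma^2,\qquad R=1+\ep\delta^2\sin(2\pi x/\delta),&&\text{if }\varkappa=0 .
\end{align*}
In both cases let $k_0=-\beta g_0$, $u_0=0$ and $\rho_0=3\beta^2+\frac12\Scal[g_0]$.
\end{Def}

These data solve the constraints and satisfy (i). Explicitly, $\rho_0-3\beta^2$ equals $\ep\delta R^{-2}\del_R(R\chi)$ if $\varkappa=1$, and $-2R''/R-(R'/R)^2$ if $\varkappa=0$. So it is $O(\ep)$, and there is a point $P$ in the perturbed region where its radial derivative is at most $-C^{-1}\ep/\delta$.

The maximal development exists and inherits the symmetries of the data \cite{CB}. The flow of $X=\nb^{-K}\vb$ identifies the future of the initial slice with an open set $\{(\varphi,x):0\leq\varphi<\varphi_{\max}(x)\}$ in $[0,\infty)\times\Sigma$. The one-form $\nb^K\gb(\vb,\cdot)$ takes the value $-1$ on $X$ and annihilates the initial slice. By the Euler equations it is invariant under the flow, so it equals $-d\varphi$. Define $t\geq1$ by $\varphi=\int_1^t\rhob_F(s)^{K/(1+K)}s^\beta ds$. This is possible for all $\varphi\geq0$ because $2\sigma>-1$. With $\zeta$ defined as before, the metric takes the form
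\[
\gb=t^{2\beta}\big(-e^{-2K\zeta}dt^2+L^2dr^2\big)+R^2d\Sigma^2,\qquad R=:t^\beta r^\varkappa b,
\]
on an open set $\Oc=\{1\leq t<t_{\max}(x)\}$, and $\vb$ is parallel to $\del_t$.

Since $\nb\vb$ is divergence free, $Lb^2e^\zeta$ is independent of $t$. We choose $r$ by $r^{2\varkappa}dr=e^\zeta R^2dl$ at $t=1$, where $dl$ is radial arc length. Then $Lb^2e^\zeta=1$. If $\varkappa=1$ we require $r=R$ for $R\geq c$ at $t=1$, and we only use the region $r\geq c-\delta$. If $\varkappa=0$, the solution is periodic in $r$ with period $O(\delta)$.

\begin{Def}[Misner--Sharp variables, cf.\ \cite{MS}]
Let $e_0=\vb=t^{-\beta}e^{K\zeta}\del_t$ and $e_1=t^{-\beta}L^{-1}\del_r$. We set
\begin{gather*}
U:=e_0R,\qquad\Gamma:=e_1R,\qquad\mu:=\varkappa+U^2-\Gamma^2,\qquad E:=\rhob R^2,\\
\Lambda:=c\,b^2e^{(1-K)\zeta},\qquad D_\pm:=\del_t\pm\Lambda\del_r=t^\beta e^{-K\zeta}(e_0\pm ce_1).
\end{gather*}
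We define $\psi$ by $\tanh\psi=U/\Gamma$ if $\varkappa=1$ and $\Gamma>|U|$, and by $\tanh\psi=\Gamma/U$ if $\varkappa=0$ and $U>|\Gamma|$.
\end{Def}

\begin{lem}[Equations of motion]\label{lem:MS}
We have
\begin{equation}\label{mass}
e_0\mu=-U(\mu+KE)/R,\qquad e_1\mu=\Gamma(E-\mu)/R,
\end{equation}
and, wherever $\psi$ is defined,
\begin{equation}\label{Riem}
(e_0\pm ce_1)(\psi\pm c\log\nb)=\frac{G_\pm}{R},\qquad G_\pm:=\mp2cU+\frac{\pm cU(E-\mu)-\Gamma(\mu+KE)}{2(\varkappa-\mu)} .
\end{equation}
\end{lem}

\begin{proof}
For a warped product, the Einstein equations determine the Hessian of $R$ on the $(t,r)$ plane. Its frame components are
\begin{equation}\label{Hess}
R_{;00}=-\frac{\mu+KE}{2R},\qquad R_{;01}=0,\qquad R_{;11}=\frac{\mu-E}{2R}.
\end{equation}
Write $\bar\nabla_{e_0}e_0=Ae_1$ and $\bar\nabla_{e_1}e_0=\theta e_1$. Then
\begin{equation}\label{MSeq}
e_0U=R_{;00}+A\Gamma,\qquad e_0\Gamma=AU,\qquad e_1U=\theta\Gamma,\qquad e_1\Gamma=R_{;11}+\theta U,
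\end{equation}
which gives \eqref{mass}. The Euler equations are $A=-Ke_1\log\nb$ and $\theta=-e_0\log\nb-2U/R$. Since $(\varkappa-\mu)d\psi=\Gamma dU-Ud\Gamma$, we obtain
\[
e_0\psi+Ke_1\log\nb=\frac{\Gamma R_{;00}}{\varkappa-\mu},\qquad e_0\log\nb+e_1\psi=-\frac{2U}R-\frac{UR_{;11}}{\varkappa-\mu}.
\]
Adding $\pm c$ times the second equation to the first gives \eqref{Riem}.
\end{proof}

\begin{Def}[Perturbation variables]
We set $Y:=(\phi_+,\phi_-,Y')$, with the maximum norm $|Y|$, where
\begin{align*}
z&:=r/t,&\phi_\pm&:=\psi-\operatorname{artanh}(\beta z)\pm c\zeta,&Y'&:=(\log b,\ \mu-\beta^2z^2)&&\text{if }\varkappa=1,\\
z&:=c,&\phi_\pm&:=\psi\pm c\zeta,&Y'&:=\gamma:=\log\big(t\sqrt\mu/(\beta b)\big)&&\text{if }\varkappa=0 .
\end{align*}
We only use these for $z$ near $c$. Note that $\beta c\leq1/\sqrt3$.
\end{Def}

The solution \eqref{FLRW} has $Y=0$. For our data, $U=\beta R$ at $t=1$, and one reads off
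\begin{equation}\label{Ydata}
|Y|+|\log b|\leq C_1\ep\quad\text{at }t=1,\qquad \del_r\phi_+(P)=c\,\del_r\zeta(P)+O(\ep)\leq-C_1^{-1}\ep/\delta ,
\end{equation}
for some constant $C_1$.

\begin{lem}\label{lem:struct}
Put $d:=\sigma+\varkappa$. Where $|Y|+|z-c|$ is small and $|\log b|\leq1$, we have
\begin{equation}\label{struct}
D_\pm\phi_\pm=t^{-1}f_\pm(z,Y),\qquad |\del_{t,r}Y'|+|\del_{t,r}\log b|\lesssim t^{-1}|Y|,
\end{equation}
with $f_\pm$ smooth, $f_\pm(z,0)=0$ and $\del_{\phi_+}f_+(c,0)=-d$. If $\varkappa=0$, the following hold up to errors $O(|Y|^2)$:
\begin{equation}\label{plane}
\begin{aligned}
tD_\pm\phi_\pm&=-\sigma\phi_\pm+\beta\phi_\mp,\qquad& t\del_t\gamma&=-(1+2\sigma)\gamma,\\
tD_\pm\log b&=\beta\gamma\pm\beta c\,\phi_\mp,& t\del_t\log b&=\beta(\gamma-K\zeta).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Let $\varkappa=1$. Then $(U,\Gamma)=\sqrt{1-\mu}\,(\sinh\psi,\cosh\psi)$ and $E=3\beta^2z^2b^2e^{(1+K)\zeta}$ are smooth functions of $(z,Y)$. By Lemma \ref{lem:MS} and the definitions of $U$ and $\Gamma$, so are $tD_\pm\phi_\pm$ and $t\del_{t,r}Y'$. These functions vanish at $Y=0$ because \eqref{FLRW} is a solution. Explicitly,
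\[
f_+=\frac{e^{-K\zeta}G_+}{zb}-\frac{\beta(\Lambda-z)}{1-\beta^2z^2}+3\beta c .
\]
At $(z,Y)=(c,0)$ we have $U=\beta c$, $\Gamma=1$, $\mu=\beta^2K$, $E=3\mu$, $G_+=-3\beta K$, and
\[
\del_{\phi_+}(\zeta,U,\Gamma,E,\Lambda)=\tfrac12\big(c^{-1},\,1,\,\beta c,\,3(1+K)\mu c^{-1},\,1-K\big).
\]
Therefore
\[
\del_{\phi_+}f_+(c,0)=\Big(\frac{3\beta K}2-1\Big)+\frac{3(1+K)(\beta-1)\mu-2\beta(1-K)}{4(1-\mu)}=-\frac\beta2-\frac\beta2=-d .
\]

Let $\varkappa=0$. Then $(U,\Gamma)=\sqrt\mu\,(\cosh\psi,\sinh\psi)$. With $\varrho:=E/(3\mu)=e^{(1+K)\zeta-2\gamma}$ we find
\begin{gather*}
tD_\pm\phi_\pm=\tfrac\beta2e^{\gamma-K\zeta}\big((1+3K\varrho)\sinh\psi\mp3c(1+\varrho)\cosh\psi\big)\pm3\beta c,\\
t\del_t\gamma=1+\beta-\tfrac{3\beta}2e^{\gamma-K\zeta}(1+K\varrho)\cosh\psi,\qquad t\del_r\gamma=\tfrac{3\beta}{2}Le^\gamma(\varrho-1)\sinh\psi,\\
t\del_t\log b=\beta e^{\gamma-K\zeta}\cosh\psi-\beta,\qquad t\del_r\log b=\beta Le^\gamma\sinh\psi .
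\end{gather*}
Since $\Lambda L=ce^{-K\zeta}$, Taylor expansion at $Y=0$ gives \eqref{struct} and \eqref{plane}.
\end{proof}

\subsection{Estimates of the amplitude}
Let $r_-(t)$ be the integral curve of $D_+$ starting at $P$. Define $\Dc_T=\{1\leq t\leq T,\ r\geq r_-(t)\}$ if $\varkappa=1$, and $\Dc_T=[1,T]\times\Tbb^3$ if $\varkappa=0$. Let $T_*$ be the supremum of those $T$ for which $r_-$ is defined on $[1,T]$ and $\Dc_T\subset\Oc$. If $\varkappa=1$, then $\Oc$ contains the domain of dependence $\{r>c+t-1\}$ of the unperturbed exterior data. By compactness, $T_*>1$ in both cases.

\begin{lem}[Spherical symmetry]\label{lem:sph}
Let $\varkappa=1$ and $t<T_*$. Then $r_-(t)<ct$, the solution equals \eqref{FLRW} for $r\geq ct$, and
\[
|Y|\leq2C_1\ep\,t^{-1/4},\qquad |z-c|\lesssim\delta\,t^{-1/4}\qquad\text{for }r_-(t)\leq r\leq ct .
\]
\end{lem}

\begin{proof}
Near \eqref{FLRW} we have $\Gamma=(1+U^2-\mu)^{1/2}$. By \eqref{mass}, \eqref{MSeq} and the Euler equations, $(\zeta,U,\mu,R)$ then solves a symmetrisable hyperbolic system with speeds $0,\pm\Lambda$. As long as $r_-(t)<ct$, local uniqueness shows that the solution equals \eqref{FLRW} for $r\geq ct$. The line $r=ct$ is then an integral curve of $D_+$, so $r_-$ never meets it.

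Assume as a bootstrap hypothesis that $|Y|\leq4C_1\ep t^{-1/4}$ in the strip $r_-(t)\leq r\leq ct$. Then $|\Lambda-c|\lesssim\ep t^{-1/4}$. Hence $ct-r_-(t)\lesssim\delta t^{3/4}$, which is the bound for $z$.

Follow an integral curve of $D_-$ backwards from a point of the strip. Within time $O(\delta t)$ it reaches either $r=ct$, where $Y=0$, or $t=1$. The second case requires $t\leq1+C\delta$. So \eqref{Ydata} and \eqref{struct} give
\[
|(\phi_-,Y')|\leq C\delta\ep\,t^{-1/4}+C_1\ep\,\mathbf 1_{\{t\leq1+C\delta\}} .
\]
Integral curves of $D_+$ stay in the strip back to $t=1$. Along them
\[
tD_+\phi_+=-\beta\phi_++O\big(|(\phi_-,Y')|+\delta|Y|\big).
\]
Since $\beta>1/4$, integration gives $|\phi_+|\leq(C_1+C\delta)\ep t^{-1/4}$. For small $\delta$ this improves the hypothesis to the stated bound.
\end{proof}

\begin{lem}[Plane symmetry]\label{lem:pl}
Let $\varkappa=0$, $t<T_*$ and $t\leq T_\ep:=\ep^{-1/(1-\sigma)}$. Then $|Y|\leq2C_1\ep t^{-\sigma}$ and $|\log b|\leq\frac12$.
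\end{lem}

\begin{proof}
Since $\sigma>-1/2$, we have
\begin{equation}\label{Teps}
\sup_{1\leq t\leq T_\ep}\ep t^{-\sigma}\leq\ep^{2/3},\qquad\int_1^{T_\ep}\ep t^{-\sigma-1}dt\lesssim\ep^{1/2}.
\end{equation}
Assume as a bootstrap hypothesis that $|Y|\leq4C_1\ep t^{-\sigma}$ and $|\log b|\leq1$. Put $\tilde\zeta=(1-e^{-(1-K)\zeta})/(1-K)$. Subtract the two equations for $\phi_\pm$ in \eqref{plane}, multiply by $e^{-(1-K)\zeta}/(2c)$, and use $t\psi\,\del_r(b^2)=O(|Y|^2)$. This gives
\begin{equation}\label{cons}
t\del_t\tilde\zeta+t\del_r(b^2\psi)=-(1+2\sigma)\tilde\zeta+O(|Y|^2).
\end{equation}
Denote the average in $r$ by $[\,\cdot\,]$. Both $\gamma$ and $[\tilde\zeta]$ are $O(\ep^2)$ at $t=1$, and both satisfy $t\del_tu=-(1+2\sigma)u+O(\ep^2t^{-2\sigma})$. Using also the last equation in \eqref{plane}, we deduce
\[
|\gamma|+|[\zeta]|+|t\del_t[\log b]|\lesssim\ep^2t^{-2\sigma}.
\]
By \eqref{struct} and periodicity, $m:=\log b-[\log b]$ is $O(\delta\ep t^{-\sigma-1})$. With \eqref{Teps}, these bounds improve the hypotheses on $\gamma$ and $b$.

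Next we use $m$ to remove the coupling between $\phi_+$ and $\phi_-$. By \eqref{plane},
\[
tD_\pm(\phi_\pm\mp m/c)=-\sigma(\phi_\pm\mp m/c)+O\big(\delta\ep t^{-\sigma-1}+\ep^2t^{-2\sigma}\big).
\]
Integrating and using \eqref{Teps} gives $t^\sigma|\phi_\pm|\leq(C_1+C\delta+C\ep^{1/2})\ep\leq2C_1\ep$.
\end{proof}

\subsection{The Riccati inequality}
The next proof uses Lax's integrating factor \cite{Lax} and an additive correction of the kind used on fixed backgrounds in \cite{OO}.

\begin{prop}\label{prop:Ric}
Under the assumptions of Theorem \ref{thm:instab}, $T_*<\infty$. If $\varkappa=0$, then $T_*<T_\ep$.
\end{prop}

\begin{proof}
Let $T<T_*$, with $T\leq T_\ep$ if $\varkappa=0$. We work on the curve $r=r_-(t)$, $1\leq t\leq T$. By assumption $d\leq1$. Lemmas \ref{lem:sph} and \ref{lem:pl} and \eqref{Teps} give
\begin{equation}\label{unif}
\int_1^T\big(|Y|+|z-c|\big)\frac{dt}t\lesssim1,\qquad t^{d-2}|Y|\lesssim\ep\,t^{-5/4},\qquad\Lambda\simeq1 .
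\end{equation}
Put $y=\del_r\phi_+$ and $\vartheta=(1-K)/(2c)>0$, so that $\Lambda=cb^2e^{\vartheta(\phi_+-\phi_-)}$. Differentiate the equation for $\phi_+$ in \eqref{struct} with respect to $r$, and substitute $2\Lambda\del_r\phi_-=D_+\phi_--t^{-1}f_-$. With $J=\del_{\phi_-}f_+/(2\Lambda)$ we get
\[
D_+y=-\vartheta\Lambda y^2+\Big(\frac\vartheta2y+\frac Jt\Big)D_+\phi_--\frac{d+O(|Y|+|z-c|)}{t}\,y+O(t^{-2}|Y|).
\]
Regard $J$ as a function of $(z,Y,b)$. Let $\Theta$ be the primitive of $e^{-\vartheta\phi_-/2}J$ with respect to $\phi_-$ that vanishes at $\phi_-=0$. By \eqref{struct}, $\Theta=O(|Y|)$ and $D_+\Theta=e^{-\vartheta\phi_-/2}JD_+\phi_-+O(t^{-1}|Y|)$. Hence $\tilde y:=e^{-\vartheta\phi_-/2}y-t^{-1}\Theta$ satisfies
\[
D_+\tilde y=-\vartheta\Lambda e^{\vartheta\phi_-/2}\,\tilde y^2-\frac{d+O(|Y|+|z-c|)}{t}\,\tilde y+O(t^{-2}|Y|).
\]
By \eqref{unif}, the linear term is removed by an integrating factor $I\simeq t^d$ with $I(1)=1$. Then $Z=-I\tilde y$ obeys
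\[
D_+Z\geq C_2^{-1}t^{-d}Z^2-C_2\ep\,t^{-5/4}.
\]
Let $\tilde Z=Z-4C_2\ep t^{-1/4}$. By \eqref{Ydata}, $\tilde Z(1)\gtrsim\ep/\delta$ for small $\delta$. Since $D_+\tilde Z\geq C_2^{-1}t^{-d}Z^2\geq0$, we have $Z\geq\tilde Z>0$, and so $D_+\tilde Z\geq C_2^{-1}t^{-d}\tilde Z^2$. It follows that
\[
\int_1^Tt^{-d}dt\leq C_2/\tilde Z(1)\lesssim\delta/\ep .
\]
Since $d\leq1$, this bounds $T$. If $\varkappa=0$ it gives $T^{1-\sigma}\leq1/(2\ep)$ for small $\delta$, and so $T_*<T_\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:instab}]
It remains to prove (ii) and (iii). By Lemmas \ref{lem:sph} and \ref{lem:pl}, $\zeta$ and $\log b$ are bounded on $\Dc:=\bigcup_{T<T_*}\Dc_T$. In particular $r_-$ is increasing and has a limit $r_*$ at $T_*$. There is a point $(T_*,r_1)\notin\Oc$, with $r_1\geq r_*$ if $\varkappa=1$. Otherwise the openness of $\Oc$ and compactness would give $\Dc_T\subset\Oc$ for some $T>T_*$. The fluid worldline $\{r=r_1,\ 1\leq t<T_*\}$ lies in $\Dc$ and is future inextendible. It has finite length, and $\log\rhob$ is bounded on it.

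Now follow the incoming radial null curves $dr/dt=-\Lambda/c$ backwards from points $(t_n,r_1)$ with $t_n\uparrow T_*$. They stay in $\Dc$ and are uniformly Lipschitz. A subsequence converges to a radial null geodesic in $\Dc$ that tends to $(T_*,r_1)$, and this geodesic is future inextendible.

If $\varkappa=1$ and $r_1>cT_*$, its final part lies in the FLRW region and has finite affine length. Otherwise $Y$ and $z-c$ are small on its final part, so $|U-\Gamma|$ is bounded below there. By \eqref{Hess}, in an affine parameter,
\[
\frac{d\log|\dot R|}{dR}=\frac{\ddot R}{\dot R^2}=\frac{R_{;00}+R_{;11}}{(U-\Gamma)^2}=-\frac{(1+K)E}{2R(U-\Gamma)^2}.
\]
The right side is bounded, and $R$ is monotone and bounded. Hence $|\dot R|$ is bounded below and the affine length is finite. This proves (ii).

Finally let $\varkappa=0$, and suppose that $e_0\rhob$ and $e_1\rhob$ are bounded for $t<T_*$. By \eqref{cons} and \eqref{struct}, $(Y,\log b)$ is then bounded in $C^1$. It solves the diagonal hyperbolic system in the proof of Lemma \ref{lem:struct}, so it extends smoothly to $t=T_*$ by the continuation principle \cite[Ch.~16]{TaPDE}. Local existence for \eqref{EE} then gives a globally hyperbolic development in which every fluid worldline continues beyond $t=T_*$. This contradicts $(T_*,r_1)\notin\Oc$ and proves (iii).
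\end{proof}

\end{document}
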